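\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\rr}{\mathfrak r}
\newcommand{\s}{\mathfrak s}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}
\title[Branching laws and interlacing]{Quotient branching laws and interlacing of multisegments for general linear groups}
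\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed-form quotient branching law for $(\GL_{n+1}(F),\GL_n(F))$, with $F$ a non-archimedean local field, that holds for all irreducible smooth representations. The space $\Hom_{\GL_n(F)}(\pi,\pi')$ is non-zero exactly when the Langlands multisegments of $\pi$ and $\pi'$ interlace, that is, satisfy an explicit system of Hall-type inequalities. This removes the unitarity hypothesis from Pattanayak's Gan--Gross--Prasad criterion. The condition involves only the endpoints of the segments and can be tested in polynomial time. We also show that it is equivalent to the dominance of two moment maps. The proof is independent of Chan's theory of generalized relevant pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a non-archimedean local field $F$, put $G_n=\GL_n(F)$, and identify $G_n$ with the subgroup of matrices $\mathrm{diag}(g,1)$ in $G_{n+1}$. For irreducible smooth representations $\pi$ of $G_{n+1}$ and $\pi'$ of $G_n$, the multiplicity one theorem \cite{AGRS} says that
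\[
\dim\Hom_{G_n}(\pi,\pi')\le 1 .
\]
The quotient branching problem asks for the pairs for which this dimension is one.

Answers that can be read off from the parameters are known for particular classes. These include generic pairs \cite{JPSS}, pairs with $\pi'$ trivial \cite{Pra,Ven}, and pairs with $\pi$ a generalized Steinberg representation \cite{CS}. For representations of Arthur type, the answer is the relevance condition of Gan, Gross and Prasad \cite{GGP}. Gurevich \cite{Gur} proved its necessity and Chan \cite{Ch1} proved the full conjecture. Pattanayak \cite[Theorem 1.1]{Pat} recently extended this criterion to all unitary representations.

For arbitrary pairs, Chan \cite{Ch2} proved a criterion of a different nature. It asks for the existence of two auxiliary multisegments for which certain iterated derivatives of $\nu^{1/2}\pi$ and $\pi'$ agree and satisfy a commutativity condition. Pattanayak \cite[\S5]{Pat} turned it into a recursive algorithm. To our knowledge, no direct condition on the parameters has been available in general. The purpose of this article is to give one.

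\subsection{Interlacing multisegments}
Let $\nu=|\det|_F$. A segment is a set $[a,b]_\rho=\{\nu^a\rho,\nu^{a+1}\rho,\dots,\nu^b\rho\}$, where $\rho$ is irreducible cuspidal, $a,b\in\R$ and $b-a\in\Z_{\ge0}$. A multisegment is a finite multiset of segments. Copies of a repeated segment count as different \emph{members} of it. Every irreducible representation is the Langlands quotient $L(\m)$ for a unique multisegment $\m$. We use the strict partial order
\[
[a',b']_\rho\ll[a,b]_\rho\iff a'<a\ \text{ and }\ b'<b .
\]

\begin{definition}[Interlacing]\label{def:interlace}
Let $\rho$ be an irreducible cuspidal representation. A \emph{$\rho$-matching} of size $k$ in a multisegment consists of $k$ distinct members $\Delta_1',\dots,\Delta_k'$ and $k$ distinct members $\Delta_1,\dots,\Delta_k$ such that
\[
\Delta_i'\ll\Delta_i,\qquad \nu^{-1/2}\rho\in\Delta_i',\qquad \nu^{1/2}\rho\in\Delta_i\qquad(1\le i\le k).
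\]
A member may occur in both lists. A segment $\Gamma$ lies \emph{inside} the matching if $\rho\in\Gamma$ and $\Delta_i'\ll\Gamma\ll\Delta_j$ for some $i$ and $j$.

Two multisegments \emph{interlace} if, for all $\rho$ and $k$, every $\rho$-matching of size $k$ in either of them has at least $k$ members of the other inside it.
\end{definition}

\begin{theorem}[General branching law]\label{thm:main}
Let $\pi=L(\m)$ and $\pi'=L(\n)$ be any irreducible smooth representations of $G_{n+1}$ and $G_n$. Then $\Hom_{G_n}(\pi,\pi')\ne0$ if and only if $\m$ and $\n$ interlace.
\end{theorem}

\begin{example}\label{ex:one}
We omit $\rho$ when it is the trivial character of $G_1$, and write $[a]=[a,a]$. Let
\[
\m=[0,3]+[1,2]+[2,5]+[3,4],
\]
so that $L(\m)$ is a representation of $G_{12}$. Let $\sigma_d$ be a cuspidal representation of $G_d$.

The representation $L([\frac32,\frac72]+[\frac52])\times\sigma_7$ is a quotient of $L(\m)|_{G_{11}}$. Indeed, its multisegment has no non-empty matching, $[\frac32,\frac72]$ lies inside every non-empty matching in $\m$, and $[\frac52]$ lies inside those of size two. On the other hand, $L([\frac12,\frac92]+[\frac52])\times\sigma_5$ is not a quotient, since none of its segments lies between $[1,2]$ and $[2,5]$.
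\end{example}

\subsection{Relevance through moment maps}
Let $V(\m)$ be the vector space with basis $e_{\Delta,\rho}$, where $\Delta$ runs over the members of $\m$ and $\rho\in\Delta$. We give $e_{\Delta,\rho}$ the degree $\rho$, and define an operator $x$ by $xe_{\Delta,\rho}=e_{\Delta,\nu\rho}$, read as zero if $\nu\rho\notin\Delta$. For two graded spaces with such operators, let $\Hom_d(V,W)$ be the space of linear maps that commute with $x$ and send each degree $\rho$ to the degree $\nu^{-d}\rho$. The space $\Hom_1(V,V)$ has a dense open subset of \emph{regular} elements, recalled in \S\ref{ss:commuting}. For a segment $I$, let $\m_I$ consist of the members of $\m$ contained in $I$.

\begin{theorem}[Equivalence]\label{thm:equiv}
In the setting of Theorem \ref{thm:main}, put $V=V(\m)$ and $W=V(\n)$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Hom_{G_n}(\pi,\pi')\neq0$.
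\item[(b)] $\m$ and $\n$ interlace.
\item[(c)] For every $\rho$ and every segment $I$, there are a $\rho$-matching $(\Delta_i',\Delta_i)_i$ of maximum size in $\m_I$ and distinct members $\Gamma_i\ni\rho$ of $\n$ with $\Delta_i'\ll\Gamma_i\ll\Delta_i$. The same holds with $\m$ and $\n$ exchanged.
\item[(d)] The two maps $(S,T)\mapsto ST$ and $(S,T)\mapsto TS$, from $\Hom_{1/2}(W,V)\times\Hom_{1/2}(V,W)$ to $\Hom_1(V,V)$ and to $\Hom_1(W,W)$, have Zariski dense images.
\item[(e)] There are $S\in\Hom_{1/2}(W,V)$ and $T\in\Hom_{1/2}(V,W)$ such that $ST$ and $TS$ are regular.
\end{enumerate}
\end{theorem}

Conditions (d) and (e) are modelled on Yun's reformulation of relevance for Arthur parameters \cite[\S4]{GGP}. A regular element takes the place of the nilpotent element of Arthur's $\mathrm{SL}_2$.

Condition (c) compares a maximum matching with a maximum flow. If $\m$ and $\n$ have $r$ members in all, only $O(r^3)$ choices of $(\rho,I)$ give different problems. Hence branching can be decided in a number of steps polynomial in $r$.

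\subsection{Unitary and unramified representations}
For $\rho$ unitary and $u,v\ge1$, the Speh multisegment $\m_\rho(u,v)$ is the sum of the segments $\nu^c[-\frac{u-1}2,\frac{u-1}2]_\rho$ for $c=-\frac{v-1}2,-\frac{v-3}2,\dots,\frac{v-1}2$. We call $L(\m)$ \emph{almost unitary} if $\m$ is a sum of multisegments $\nu^\alpha\m_\rho(u,v)$ with $-\frac12<\alpha<\frac12$. Unitary representations are almost unitary \cite{Tad}. Let $d_\m(\Delta)$ be the multiplicity of $\Delta$ in $\m$.

\begin{corollary}\label{cor:unitary}
Suppose that each of $\pi=L(\m)$ and $\pi'=L(\n)$ is unramified or almost unitary. Then $\Hom_{G_n}(\pi,\pi')\ne0$ if and only if, for every segment $\Delta$,
\begin{equation}\label{eq:star}
\begin{aligned}
d_\n(\Delta)&\ge\min\{d_\m(\nu^{-1/2}\Delta),\,d_\m(\nu^{1/2}\Delta)\},\\
d_\m(\Delta)&\ge\min\{d_\n(\nu^{-1/2}\Delta),\,d_\n(\nu^{1/2}\Delta)\}.
\end{aligned}\tag{$\star$}
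\end{equation}
\end{corollary}

In Section \ref{sec:special} we check that the unitary case of this corollary is Pattanayak's theorem. We also treat ladder representations there, and describe the irreducible quotients of Bernstein--Zelevinsky derivatives in closed form. Archimedean fields (see \cite{CC}) and higher Ext groups are not considered.

\subsection{Method of proof}
Section \ref{sec:reduction} shows that non-vanishing survives the deletion of any $\ll$-maximal or $\ll$-minimal segment. Necessity of interlacing then follows by comparing cuspidal supports. Section \ref{sec:moment} is linear algebra and leads from (b) to (d). Its main device is to adjoin new maximal segments until $T$ becomes surjective. In Section \ref{sec:construction} we show that a surjective $T$ yields a quotient of a Bernstein--Zelevinsky derivative, and hence a non-zero homomorphism. The new segments are then deleted.

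Several ingredients are borrowed. The filtration of an induced representation, the replacement of a factor by a cuspidal one, and the interchange of $\pi$ and $\pi'$ are taken from \cite{Ch1}. Deletion at the extremes of the cuspidal support appears in \cite[Propositions 5.1 and 5.2]{Pat}. Lemma \ref{lem:socle} is due to Lapid and M\'inguez \cite{LM1}, who relate socles of induced representations to commuting varieties in \cite{LM2}. Flows were used to describe the Zelevinsky involution in \cite{KZ}.

\section{Notations and preliminaries}

Representations are smooth and complex. Parabolic induction $\times$ and Jacquet modules are normalized and refer to block upper triangular subgroups. A constituent is an irreducible subquotient. The \emph{line} of $\rho$ is $\{\nu^i\rho:i\in\Z\}$. We define $\ell(\m)$ by requiring that $L(\m)$ be a representation of $G_{\ell(\m)}$. Facts stated without reference are in \cite{BZ,Zel}.

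\subsection{Langlands and Zelevinsky classification}\label{ss:class}
For $\Delta=[a,b]_\rho$, let $Z(\Delta)$ and $\St(\Delta)$ be the irreducible subrepresentation and the irreducible quotient of $\nu^a\rho\times\dots\times\nu^b\rho$. We say that $\Delta'$ \emph{precedes} $\Delta$ if $\Delta'\ll\Delta$ and $\Delta'\cup\Delta$ is a segment. Number the members of $\m$ so that $\Delta_i$ does not precede $\Delta_j$ for $i<j$, and put
\[
\lambda(\m)=\St(\Delta_1)\times\dots\times\St(\Delta_r),\qquad
\zeta(\m)=Z(\Delta_1)\times\dots\times Z(\Delta_r).
\]
Then $L(\m)$ is the unique irreducible quotient of $\lambda(\m)$, and the socle of the same product taken in the reverse order. The socle $Z(\m)$ of $\zeta(\m)$ is irreducible, and $L(\m)=Z(\m^\#)$ for an involution $\m\mapsto\m^\#$. Every non-zero subrepresentation of $\lambda(\m)$ is generic \cite{JS}. Representations of finite length supported on different lines commute under $\times$, and $L(\m)$ is the product of its parts on the various lines.

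The non-zero Jacquet modules of $\St([a,b]_\rho)$ for two blocks are $\St([c+1,b]_\rho)\boxtimes\St([a,c]_\rho)$. We allow blocks of size zero. The geometric lemma therefore gives the following.
\begin{itemize}
\item[(J)] If $\tau_1\boxtimes\tau_2$ is a constituent of a Jacquet module of $L(\m)$, then the cuspidal support of $\tau_2$ is a sum of initial parts of the members of $\m$, and that of $\tau_1$ is the sum of the complementary final parts.
\end{itemize}

Let $\theta(g)={}^tg^{-1}$. Twisting by $\theta$ is exact, commutes with restriction to $G_n$, reverses products, and sends an irreducible representation to its contragredient. Thus $\theta L(\m)=L(\m^\vee)$ and $\theta\lambda(\m)=\lambda(\m^\vee)$, where $[a,b]_\rho^\vee=[-b,-a]_{\rho^\vee}$.

\subsection{Derivatives and filtrations}\label{ss:der}
The Bernstein--Zelevinsky derivative $\pi^{(j)}$ is obtained by taking Whittaker coinvariants in the second block, of size $j$, of a Jacquet module of $\pi$. Put ${}^{(j)}\pi=\theta((\theta\pi)^{(j)})$. These functors are exact, and $(\pi_1\times\pi_2)^{(j)}$ has a filtration with pieces $\pi_1^{(i)}\times\pi_2^{(j-i)}$ (the Leibniz rule).

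The non-zero derivatives of $\St([a,b]_\rho)$ are the $\St([c,b]_\rho)$ with $a\le c\le b+1$. Those of $Z([a,b]_\rho)$ are itself and $Z([a,b-1]_\rho)$. The highest non-zero derivative of $Z(\m)$ is $Z(\m^-)$, where $\m^-$ is obtained by removing the last point of each member.

We need two filtrations on restrictions from $G_{N+1}$ to $G_N$.
\begin{itemize}
\item[(F1)] (\cite[\S3]{BZ}, \cite[Lemma 2.4]{CS}.) Let $\pi$ and $\pi'$ be representations of finite length of $G_{N+1}$ and $G_N$. There is a filtration $\pi|_{G_N}=\pi_0\supset\dots\supset\pi_{N+1}=0$ with
\[
\Ext^*_{G_N}(\pi_{i-1}/\pi_i,\pi')\cong\Ext^*_{G_{N+1-i}}\big(\nu^{1/2}\pi^{(i)},{}^{(i-1)}\pi'\big).
\]
\item[(F2)] (\cite[\S4.13]{BZ}, \cite[Proposition 5.13]{Ch1}.) Let $\delta$ and $X$ be representations of $G_k$ and $G_m$, with $k\ge1$ and $k+m=N+1$. Then $(\delta\times X)|_{G_N}$ has a filtration with pieces $\nu^{1/2}\delta^{(j)}\times R_j(X)$ for $0\le j\le k$. The piece $j=k$ is a subrepresentation, and the piece $j=0$ is omitted if $m=0$. The smooth representation $R_j(X)$ depends only on $j$ and $X$, and $R_2(X)$ is the compact induction $\mathrm{ind}_{G_m}^{G_{m+1}}X$.
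\end{itemize}

\subsection{The commuting variety}\label{ss:commuting}
When $\rho$ is fixed, we write the degree $\nu^c\rho$ as $c$. A map out of $V([a,b])$ is determined by the image of the generator, so that
\begin{equation}\label{eq:hom}
\Hom_d(V([a,b]),U)\cong\{u\in U_{a-d}:x^{b-a+1}u=0\}.
\end{equation}
In particular, $\Hom_d(V([a,b]),V([a',b']))$ is one-dimensional if $a-d$ is a point of $[a',b']$ and $b'\le b-d$, and is zero otherwise. In the first case it is spanned by the \emph{basic map} $e_c\mapsto e_{c-d}$.

For a finite-dimensional graded space $V$, let $\Lambda(V)$ be the variety of commuting pairs $(x,y)$ of operators of degrees $1$ and $-1$. We use the Zariski topology throughout. The \emph{type} of $(x,y)$ is the multisegment $\m$ with $(V,x)\cong V(\m)$. The graded Jordan blocks of $y$ define a second multisegment, the \emph{Jordan type} of $y$. Let $\Lambda_\m$ be the set of points of type $\m$, and $\Lambda^\p$ the set of points at which $y$ has Jordan type $\p$.

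The sets $\Lambda_\m$ are the conormal bundles of the finitely many orbits of operators $x$. Their closures are therefore the irreducible components of $\Lambda(V)$ \cite{Pya}. The same holds for the sets $\Lambda^\p$, and by M{\oe}glin and Waldspurger \cite{MW},
\[
\overline{\Lambda_\m}=\overline{\Lambda^{\m^\#}} .
\]
A point is \emph{regular} if it lies on only one component. Equivalently, the type is constant near it. An element $y\in\Hom_1(V(\m),V(\m))$ is regular if $(x,y)$ is. We record the immediate consequences.
\begin{itemize}
\item[(C1)] The regular points of type $\m$ form an open subset of $\Lambda(V)$, on which $y$ has Jordan type $\m^\#$. The regular elements of $\Hom_1(V(\m),V(\m))$ form a dense open subset.
\item[(C2)] Consider an algebraic family of points of $\Lambda(V)$, together with an algebraic family of $(x,y)$-stable graded subspaces of fixed graded dimension. The parameters for which the quotient is regular of a given type form an open set.
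\end{itemize}
For (C2), identify the quotients locally with a fixed complement and apply (C1).

\begin{lemma}\label{lem:rank}
Let $V=V(\m)$. The following numbers are equal:
\begin{enumerate}
\item the maximum size of a $\rho$-matching in $\m$;
\item the maximum rank of $y:V_{\nu^{1/2}\rho}\to V_{\nu^{-1/2}\rho}$, for $y\in\Hom_1(V,V)$;
\item the number of members of $\m^\#$ containing both $\nu^{1/2}\rho$ and $\nu^{-1/2}\rho$.
\end{enumerate}
Every regular $y$ attains the maximum in \textup{(2)}.
\end{lemma}

\begin{proof}
By \eqref{eq:hom}, the matrix in (2) has arbitrary independent entries at the positions $(\Delta',\Delta)$ with $\Delta'\ll\Delta$, and zeros elsewhere. So (1) equals (2). The rest follows from (C1).
\end{proof}

\subsection{A socle formula}
The next lemma is contained in \cite[Corollary 6.8]{LM1}; see also \cite[Theorem 3.1]{Pat}. We include a proof of the form we need.

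\begin{lemma}\label{lem:socle}
Let $\Delta=[a,b]_\rho$, and let $\p$ and $\rr$ be multisegments on its line. Suppose that all members of $\p$ end at or before $b$, and all members of $\rr$ end after $b$. Put $\p_+=\p+[a]_\rho+\dots+[b]_\rho$. Then
\[
L(\p_+^\#+\rr)\hookrightarrow\St(\Delta)\times L(\p^\#+\rr).
\]
\end{lemma}

\begin{proof}
First, $\St(\Delta)\times Z([c,b]_\rho)$ is irreducible for $c\le b$. Indeed, the highest derivative of any constituent does not have $\nu^b\rho$ in its support. By the Leibniz rule, all the derivatives of the product together have only one constituent with this property. In particular, the two factors commute.

Write $\p=\p_b+\p_{<b}$, where $\p_b$ consists of the members ending at $b$. Then
\[
\St(\Delta)\times\zeta(\p)\cong\zeta(\p_b)\times\St(\Delta)\times\zeta(\p_{<b})
\hookrightarrow\zeta(\p_b)\times\nu^b\rho\times\St([a,b-1]_\rho)\times\zeta(\p_{<b}).
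\]
By induction on the length of $\Delta$, this embeds in $\zeta(\p_+)$. Hence $\omega=\St(\Delta)\times Z(\p)$ has socle $Z(\p_+)$.

Let $\pi$ be an irreducible subrepresentation of $\St(\Delta)\times L(\p^\#+\rr)\subset\omega\times L(\rr)$. Then $\pi\hookrightarrow L(\mathfrak q)\times L(\rr)$ for some constituent $L(\mathfrak q)$ of $\omega$. Since the members of $\mathfrak q$ end before those of $\rr$, we get $\pi=L(\mathfrak q+\rr)$. By Frobenius reciprocity, $Z(\p_+)\boxtimes L(\rr)$ is a constituent of a Jacquet module of $\pi$, and hence of $L(\mathfrak q)\times L(\rr)$. By the geometric lemma and (J), the only constituent of that Jacquet module whose first factor is supported in degrees $\le b$ is $L(\mathfrak q)\boxtimes L(\rr)$. Thus $\mathfrak q=\p_+^\#$.
\end{proof}

\section{Reduction process and necessity of interlacing}\label{sec:reduction}

\subsection{Pairs of arbitrary ranks}
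The two lemmas below are versions of the transfer and duality arguments of \cite[\S\S3--4]{Ch1}.

\begin{lemma}[Replacement]\label{lem:replace}
Let $\delta$, $X$, $Y$ be irreducible representations of $G_k$, $G_{N+1-k}$, $G_N$, with $k\ge1$ and $\delta$ generic. Suppose that, for $0\le j<k$, no constituent of $\nu^{1/2}\delta^{(j)}$ has the same cuspidal support as the second factor of a constituent of a Jacquet module of $Y$. Then
\[
\Hom_{G_N}(\delta\times X,Y)\cong\Hom_{G_N}(R_k(X),Y).
\]
\end{lemma}

\begin{proof}
Let $j<k$. By second adjointness, $\Ext^*(\nu^{1/2}\delta^{(j)}\times R_j(X),Y)$ is computed from the opposite Jacquet module of $Y$, which is a standard Jacquet module with its two blocks exchanged. These groups vanish by the hypothesis and the action of the Bernstein centre of $G_{k-j}$. Since $\delta^{(k)}=\C$, the claim follows from (F2).
\end{proof}

Let $\m$ and $\n$ be any multisegments, and let $N\ge\max\{\ell(\m)-1,\ell(\n)\}$. Choose multisegments $\s$ and $\s'$ of one-point segments with $\ell(\m+\s)=N+1$ and $\ell(\n+\s')=N$. We require their points to be \emph{auxiliary}: none of them is a twist by a real power of $\nu$ of another one, or of a point of $\m+\n$. Such choices exist, as one sees by twisting with unitary unramified characters. Put
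\[
h_N(\m,\n)=\dim\Hom_{G_N}\big(L(\m+\s),L(\n+\s')\big).
\]
In the setting of Theorem \ref{thm:main}, we have $h_n(\m,\n)=\dim\Hom_{G_n}(\pi,\pi')$.

\begin{lemma}[Interchange]\label{lem:swap}
The number $h_N(\m,\n)$ is independent of $\s$ and $\s'$, and
\[
h_N(\m,\n)=h_N(\m^\vee,\n^\vee)=h_{N+1}(\n,\m)=h_{N+2}(\m,\n).
\]
\end{lemma}

\begin{proof}
Put $\tau=L(\m+\s)$ and $\tau'=L(\n+\s')$. If $\s$ is non-empty, Lemma \ref{lem:replace} with $\delta=L(\s)$ shows that $\dim\Hom_{G_N}(\tau,\tau')$ does not change when $\s$ alone is changed. Let $\sigma$ be a further auxiliary cuspidal representation of $G_2$. By Lemma \ref{lem:replace}, Frobenius reciprocity and $\theta$,
\[
\Hom_{G_{N+1}}(\sigma\times\tau',\tau)\cong\Hom_{G_{N+1}}(\mathrm{ind}_{G_N}^{G_{N+1}}\tau',\tau)\cong\Hom_{G_N}(\tau^\vee,\tau'^\vee)\cong\Hom_{G_N}(\tau,\tau').
\]
Applying Lemma \ref{lem:replace} to the left side with $\delta=\sigma\times L(\s')$ shows that $\s'$ alone may be changed too. Any two choices of $(\s,\s')$ can be compared through a third one that is auxiliary to both. This proves independence. The equalities follow from $\theta$ and the displayed isomorphism.
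\end{proof}

\subsection{Deleting extreme segments}

\begin{proposition}[Reduction]\label{prop:delete}
Suppose that a member of $\m$ or of $\n$ is maximal or minimal for $\ll$ among all the members of $\m+\n$. Then deleting it does not decrease $h_N(\m,\n)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:swap}, it suffices to treat a maximal member $\Delta=[a,b]_\rho$ that belongs to $\m$. Put $X=L(\m-\Delta+\s)$ and $Y=L(\n+\s')$. Since $\Delta$ precedes no member of $\m$, the representation $L(\m+\s)$ is a quotient of $\St(\Delta)\times X$.

We check the hypothesis of Lemma \ref{lem:replace} for $\delta=\St(\Delta)$. If it fails, then by (J) some segment $[c+\frac12,b+\frac12]_\rho$ with $a\le c\le b$ is a sum of initial parts of members of $\n$. One of these parts contains $\nu^{b+1/2}\rho$. The corresponding member $\Gamma$ starts after $a$ and ends after $b$. So $\Delta\ll\Gamma$, contrary to maximality.

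Let $\sigma$ be an auxiliary cuspidal representation of the same group as $\St(\Delta)$. Two applications of Lemma \ref{lem:replace} give
\[
h_N(\m,\n)\le\dim\Hom_{G_N}(\St(\Delta)\times X,Y)=\dim\Hom_{G_N}(\sigma\times X,Y)=h_N(\m-\Delta,\n).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:necessary}
If $h_N(\m,\n)\ne0$, then $\m$ and $\n$ interlace.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:swap}, it suffices to consider a $\rho$-matching $(\Delta_i',\Delta_i)$ of size $k\ge1$ in $\m$. The members of $\m+\n$ that are neither equal to nor below any $\Delta_j$ form an upward closed set. By Proposition \ref{prop:delete}, we may delete them one at a time from the top. Likewise, we may delete from the bottom all members that are neither equal to nor above any $\Delta_i'$. The matching survives, and now every member of $\n$ containing $\rho$ lies inside it. It remains to show that there are at least $k$ such members.

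Put $\tau=L(\m+\s)$ and $\tau'=L(\n+\s')$. By (F1), the representations $\nu^{1/2}\tau^{(i)}$ and ${}^{(i-1)}\tau'$ have a common constituent for some $i$. Its cuspidal support is contained in that of $\tau'$. Since $\tau\subset\zeta(\m^\#+\s)$, the Leibniz rule shows that this support contains that of $\nu^{1/2}(\m^\#)^-$, with multiplicities. The multiplicity of $\rho$ in the latter is the number of members of $\m^\#$ containing both $\nu^{\pm1/2}\rho$. This number is at least $k$ by Lemma \ref{lem:rank}.
\end{proof}

\section{Interlacing and moment maps}\label{sec:moment}

Let $V=V(\m)$ and $W=V(\n)$. Throughout, $S$ and $T$ denote elements of $\Hom_{1/2}(W,V)$ and $\Hom_{1/2}(V,W)$. For $y\in\Hom_1(V,V)$ and a segment $I$, let $y_I$ be the diagonal block of $y$ on the summand $V_I=V(\m_I)$.

\begin{definition}
An element $y\in\Hom_1(V,V)$ is \emph{rank-generic} if, for every $I$, the map $y_I$ has the largest possible rank in every degree. Let $\Omega(V,W)\subset\Hom_1(V,V)$ be the closure of the set of all products $ST$. We say that $W$ \emph{dominates} $V$ if $\Omega(V,W)=\Hom_1(V,V)$. We say that $W$ \emph{weakly dominates} $V$ if $\Omega(V,W)$ contains a rank-generic element.
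\end{definition}

Being rank-generic amounts to finitely many open conditions. Hence $W$ weakly dominates $V$ if and only if $ST$ is rank-generic for all $(S,T)$ in a dense open set. For this it is enough that each condition separately be met by some product $ST$.

All these notions decompose over pairs consisting of a line for $\m$ and its $\nu^{1/2}$-twist for $\n$. In the proofs of this section we therefore assume that $V$ is graded by $\Z$ and $W$ by $\frac12+\Z$. The roles of $V$ and $W$ are symmetric.

\subsection{From inequalities to ranks}

\begin{lemma}\label{lem:menger}
For any $\m$ and $\n$, condition \textup{(b)} of Theorem \ref{thm:equiv} implies \textup{(c)}, and \textup{(c)} implies that $V$ and $W$ weakly dominate each other.
\end{lemma}

\begin{proof}
Assume (b), and take a $\rho$-matching $(\Delta_i',\Delta_i)$ of maximum size $k$ in $\m_I$. Form a directed graph with three disjoint layers: the $\Delta_i'$, the members of $\n$ containing $\rho$, and the $\Delta_i$. Edges go from each layer to the next according to $\ll$.

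Suppose that a set of vertices meets every path from the first layer to the third, and has $p$ elements in the outer layers. At least $k-p$ of the pairs $(\Delta_i',\Delta_i)$ avoid it. These pairs form a $\rho$-matching, and every member of $\n$ inside that matching belongs to the set. By (b), the set has at least $k$ elements. Menger's theorem now gives $k$ disjoint paths, which is (c).

Assume (c), and fix $\rho$ and $I$. Let $T$ be the sum of the basic maps $V(\Delta_i)\to V(\Gamma_i)$, and $S$ the sum of the basic maps $V(\Gamma_i)\to V(\Delta_i')$. The rank of $(ST)_I$ in degree $\nu^{1/2}\rho$ is the size of the matching. This is the largest possible rank by Lemma \ref{lem:rank}.
\end{proof}

\subsection{Regular elements and truncation}\label{ss:glue}
Let $U$ be a graded space concentrated in degrees $\le b$. Let $V''=V(\rr)$, with operator $x''$, where all members of $\rr$ end after $b$. By \eqref{eq:hom}, for any operator $x'$ of degree one on $U$, we have $\Hom_0(U,V'')=\Hom_1(U,V'')=0$. Moreover, a map $g\in\Hom_1(V'',U)$ is given by arbitrary images, of the correct degrees, of the generators of $V''$.

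Let $\mathcal G(U)$ be the vector space whose elements $\gamma$ consist of such a list of images and an element $y''\in\Hom_1(V'',V'')$. It does not depend on $x'$. We obtain a morphism
\[
\Lambda(U)\times\mathcal G(U)\to\Lambda(U\oplus V''),\qquad
(x',y')*\gamma=\left(\begin{pmatrix}x'&0\\0&x''\end{pmatrix},\begin{pmatrix}y'&g\\0&y''\end{pmatrix}\right).
\]
Its image contains every point whose first operator has the form $x'\oplus x''$.

\begin{lemma}\label{lem:regular}
With this notation, the following hold.
\begin{enumerate}
\item If $u*\gamma$ is regular, then $u$ is regular.
\item For any operator $y'$ of degree $-1$ on $U$, there are an $x'$ commuting with $y'$ and a $\gamma$ such that $(x',y')*\gamma$ is regular.
\item Every regular element of $\Hom_1(V,V)$ is rank-generic.
\item Let $K\cong V(\kk)$ for a multisegment $\kk$. The dimension of $\{\iota\in\Hom_0(K,V):y\iota=0\}$ is the same for all rank-generic $y$.
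\end{enumerate}
\end{lemma}

\begin{proof}
(1) The type of $u_1*\gamma$ is the type of $u_1$ plus $\rr$. It is constant for $u_1$ near $u$, so the type of $u_1$ is constant there too.

(2) Let $\p$ be the Jordan type of $y'$, and put $C=\overline{\Lambda^\p}=\overline{\Lambda_{\p^\#}}$. The pairs $(u,\gamma)\in C\times\mathcal G(U)$ with $u*\gamma$ regular form an open set. It is non-empty, because there are regular points of type $\p^\#+\rr$. So it meets $\Lambda^\p\times\mathcal G(U)$. Conjugating by a graded automorphism of $U$, we can make the second operator of $u$ equal to $y'$.

(3) By (1), discarding the members that end after a given degree preserves regularity. Taking linear duals and reversing the grading gives the same for the members that start before a given degree. Thus $y_I$ is regular for every $I$, and Lemma \ref{lem:rank} applies.

(4) We may take $K=V([a,b])$. Let $I$ end at $b$ and start before all members of $\m$. Then $y$ preserves $V_I$, and $\Hom_0(K,V)=(V_I)_a$ by \eqref{eq:hom}. So the space in question is the kernel of $y_I$ in degree $a$.
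\end{proof}

\subsection{Adjoining maximal segments}

\begin{lemma}[Enlargement]\label{lem:enlarge}
By successively adjoining segments to $\m$ or to $\n$, one can reach a pair $(\widetilde V,\widetilde W)$ with the following properties.
\begin{enumerate}
\item Each new segment is $\ll$-maximal when it is adjoined. Its end can be taken beyond any given bound.
\item The space $\Hom_{1/2}(\widetilde V,\widetilde W)$ contains a surjection.
\item $\widetilde W$ dominates $\widetilde V$ if and only if $W$ dominates $V$. If $W$ weakly dominates $V$, then $\widetilde W$ weakly dominates $\widetilde V$. Both assertions also hold with the roles exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\frac12\Z$, consider the property
\begin{itemize}
\item[(H$_a$)] for some $(S,T)$, the image of the operator $S+T$ on $V\oplus W$ contains all the graded pieces of degree $\le a-1$.
\end{itemize}
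It holds for $a$ small. When it holds, it holds for a dense open set of pairs $(S,T)$.

Assume (H$_a$), say with $a\in\Z$; the other case is symmetric. Choose an integer $B\ge a$ greater than all the ends present. Put $k=\dim W_{a-1/2}$ and $P=V([a,B])^{\oplus k}$, and replace $V$ by $V\oplus P$. By \eqref{eq:hom},
\begin{gather*}
\Hom_{1/2}(W,P)=0,\qquad \Hom_1(V\oplus P,P)=0,\\
\Hom_{1/2}(P,W)\cong W_{a-1/2}^{\oplus k},\qquad\Hom_1(P,V)\cong V_{a-1}^{\oplus k}.
\end{gather*}
The generators of $P$ can be mapped onto a basis of $W_{a-1/2}$. So the new pair satisfies (H$_{a+1/2}$).

We check that this step satisfies (3). Since $S$ has no component in $P$, we have $\Omega(W,V\oplus P)=\Omega(W,V)$. By (H$_a$), a general $S$ maps $W_{a-1/2}$ onto $V_{a-1}$. Composition with such an $S$ maps $\Hom_{1/2}(P,W)$ onto $\Hom_1(P,V)$. Therefore
\[
\Omega(V\oplus P,W)=\Omega(V,W)\times\Hom_1(P,V)
\]
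inside $\Hom_1(V\oplus P,V\oplus P)=\Hom_1(V,V)\times\Hom_1(P,V)$. This proves the assertions on domination.

For weak domination, it remains to show that $(y,g)$ is rank-generic when $y$ is rank-generic and $g$ is general. Consider the rank of $(y,g)_I$ in degree $c$. It equals the rank $\rk_cy_I$ of $y_I$ in that degree, unless $c\in[a,B]\subset I$. In that case, $g$ adds $k$ columns to the matrix of $y_I$. They are arbitrary vectors in the subspace $E\subset(V_I)_{c-1}$ spanned by the members starting before $a$. The largest rank, as $g$ varies, is
\[
\min\big\{\rk_cy_I+k,\ \dim\big(E+y_I(V_I)_c\big)\big\}=\min\big\{\rk_cy_I+k,\ \dim E+\rk_cy_{[a,B]}\big\}.
\]
The equality holds because $y$ preserves the sum of the summands starting before $a$, and all members of $\m$ end before $B$. The right side is largest when $y$ is rank-generic, as required.

Perform these steps for successive values of $a$. Stop after a step in which $a$ is an integer greater than all the original starting points. The generators of $\widetilde W$ then have degrees $\le a-\frac12$. By (H$_{a+1/2}$) they lie in the image of some $T$. This $T$ is surjective, since it commutes with $x$.
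\end{proof}

\subsection{From ranks to dominance}

\begin{lemma}\label{lem:surjective}
Suppose that $\Hom_{1/2}(V,W)$ contains a surjection, that $V$ dominates $W$, and that $W$ weakly dominates $V$. Then $W$ dominates $V$.
\end{lemma}

\begin{proof}
Choose $(S,T)$ such that $T$ is surjective, $TS$ is regular and $y_0=ST$ is rank-generic. These are three non-empty open conditions. Put $K=\ker T$. Since $Ty_0=(TS)T$, the map $T$ identifies $(V/K,x,y_0)$ with $(W,x,TS)$, up to a shift of degrees. So this quotient is regular of type $\nu^{1/2}\n$.

By Lemma \ref{lem:regular}(4), the pairs $(y,\iota)$ with $y$ rank-generic, $\iota\in\Hom_0(K,V)$ and $y\iota=0$ form a vector bundle over an open subset of $\Hom_1(V,V)$. Consider the pairs for which $\iota$ is injective and $(V/\iota K,x,y)$ is regular of type $\nu^{1/2}\n$. They form an open set by (C2), and we have just found one of them. The corresponding elements $y$ therefore form a dense subset of $\Hom_1(V,V)$.

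Each such $y$ factors through $V/\iota K$, which is a shift of $W$. So $y=S'T'$ for some $S'$ and $T'$.
\end{proof}

\begin{proposition}\label{prop:dominate}
If $V$ and $W$ weakly dominate each other, then they dominate each other.
\end{proposition}

\begin{proof}
We use induction on the number of members of $\m+\n$, the empty case being trivial. By symmetry, we may assume that the largest end $B$ occurs in $\m$. Write $V=V_0\oplus P$, where $P$ is the sum of the summands ending at $B$.

Every $S$ takes values in $V_0$, by \eqref{eq:hom}. Hence $\Omega(W,V)=\Omega(W,V_0)$, and the diagonal block of $ST$ on $V_0$ is $S\circ T|_{V_0}$. This block is rank-generic if $ST$ is, because $V_0=V_I$ for a segment $I$. Thus $V_0$ and $W$ weakly dominate each other. By induction $V_0$ dominates $W$, and so $V$ dominates $W$.

Now enlarge $(V,W)$ as in Lemma \ref{lem:enlarge}. The pair $(\widetilde V,\widetilde W)$ satisfies the hypotheses of Lemma \ref{lem:surjective}. So $\widetilde W$ dominates $\widetilde V$, and $W$ dominates $V$ by Lemma \ref{lem:enlarge}(3).
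\end{proof}

\section{Construction of quotients}\label{sec:construction}

\subsection{Regular quotients and derivatives}

\begin{proposition}\label{prop:embed}
Let $X=(V,x,y)$ be regular of type $\m$. Let $K\subset\ker y$ be an $x$-stable graded subspace such that $X/K$ is regular, of type $\ttt$. Then
\[
L(\m)\hookrightarrow\lambda(\kk)\times L(\ttt)
\]
for some multisegment $\kk$.
\end{proposition}

\begin{proof}
We may work on a single line. We use induction on $\dim K$, the case $K=0$ being trivial. Let $b$ be the top degree of $K$. Choose an $x$-stable decomposition $K=D\oplus K_1$ with $D\cong V(\Delta)$ and $\Delta=[a,b]$. We shall deform $(X,K)$ so that $X/D$ becomes regular too.

Write $\m=\m'+\rr$, where $\rr$ consists of the members ending after $b$. Correspondingly, write $V=U\oplus V''$ and $X=(x',y')*\gamma_0$ as in \S\ref{ss:glue}. We have $K\subset U$, since $\Hom_0(K,V'')=0$.

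Every non-zero $x$-stable subspace of $D$ contains $D_b$, whereas $y'U$ vanishes in degree $b$. Hence $D\cap y'U=0$. Choose a graded complement $E\supset y'U$ of $D$ in $U$. On $U=D\oplus E$ we have
\[
x'=\begin{pmatrix}x_D&f\\0&x_1\end{pmatrix},\qquad y'=\begin{pmatrix}0&0\\0&y_1\end{pmatrix}.
\]
The relation $x'y'=y'x'$ says that $fy_1=0$ and $x_1y_1=y_1x_1$. So we may replace $x_1$ by any operator $\xi$ of degree one commuting with $y_1$. Denote the resulting operator on $U$ by $x'(\xi)$.

The pairs $z=(\xi,\gamma)$, with $\gamma\in\mathcal G(U)$, form a vector space. Put $X_z=(x'(\xi),y')*\gamma$. In each $X_z$, the subspace $D$ is killed by $y$ and carries the same operator $x_D$. Moreover
\[
X_z/D=(\xi,y_1)*\bar\gamma ,
\]
where $\gamma\mapsto\bar\gamma$ is the natural surjection $\mathcal G(U)\to\mathcal G(E)$. By Lemma \ref{lem:regular}(2), the quotient $X_z/D$ is regular for a dense open set of $z$.

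The set of $z$ for which $X_z$ is regular of type $\m$ is open and contains $(x_1,\gamma_0)$. Over it, the graded maps $\iota:K_1\to X_z$ that commute with $x$ and satisfy $y\iota=0$ form a vector bundle, by Lemma \ref{lem:regular}(3),(4). The total space is irreducible. By (C2), it has a non-empty open subset on which $D\oplus K_1\to X_z$ is injective with regular cokernel of type $\ttt$. Choose a point of this subset at which $X_z/D$ is regular, and replace $(X,K)$ by $(X_z,D\oplus\iota K_1)$.

Let $\p$ be the Jordan type of $y_1$. The Jordan type of $y'$ is $\p_+=\p+[a]+\dots+[b]$. Both $(x'(\xi),y')$ and $(\xi,y_1)$ are regular, by Lemma \ref{lem:regular}(1). It follows from (C1) that $\m=\p_+^\#+\rr$ and that $X/D$ has type $\m_1=\p^\#+\rr$. Lemma \ref{lem:socle} and the induction hypothesis for $(X/D,K/D)$ give
\[
L(\m)\hookrightarrow\St(\Delta)\times L(\m_1)\hookrightarrow\St(\Delta)\times\lambda(\kk_1)\times L(\ttt)
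\]
for some $\kk_1$. The support of $\kk_1$ is the graded dimension of $K/D$, so no member of $\kk_1$ ends after $b$. Hence $\St(\Delta)\times\lambda(\kk_1)=\lambda(\Delta+\kk_1)$.
\end{proof}

\begin{corollary}\label{cor:derivative}
Suppose that $V(\m)$ and $V(\n)$ dominate each other and that $\Hom_{1/2}(V(\m),V(\n))$ contains a surjection. Then $L(\n^\vee)$ is a quotient of $\nu^{1/2}L(\m^\vee)^{(j)}$, where $j=\ell(\m)-\ell(\n)$.
\end{corollary}

\begin{proof}
Choose $(S,T)$ with $T$ surjective and $ST$, $TS$ regular. Apply Proposition \ref{prop:embed} with $y=ST$, $K=\ker T$ and $\ttt=\nu^{1/2}\n$, and twist by $\theta$. This gives
\[
L(\m^\vee)\hookrightarrow\nu^{-1/2}L(\n^\vee)\times\lambda(\kk^\vee).
\]
By Frobenius reciprocity, a Jacquet module of $L(\m^\vee)$ maps onto $\nu^{-1/2}L(\n^\vee)\boxtimes\lambda_0$, for some non-zero subrepresentation $\lambda_0$ of $\lambda(\kk^\vee)$. Since $\lambda_0$ is generic, taking Whittaker coinvariants in the second block proves the claim.
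\end{proof}

\begin{lemma}\label{lem:layer}
If $L(\n)$ is a quotient of $\nu^{1/2}L(\m)^{(j)}$ for some $j\ge0$, then $h_N(\m,\n)\ne0$ for all $N>\ell(\m)$.
\end{lemma}

\begin{proof}
Take auxiliary cuspidal representations $\sigma$ of $G_s$ and $\sigma'$ of $G_{s'}$, where $s=N+1-\ell(\m)$ and $s'=N-\ell(\n)$. Put $\tau=\sigma\times L(\m)$ and $\tau'=\sigma'\times L(\n)$, and consider the filtration (F1) of $\tau$.

For $i\le s'$, every constituent of ${}^{(i-1)}\tau'$ has $\sigma'$ in its support, and no constituent of $\nu^{1/2}\tau^{(i)}$ does. So $\Ext^*(\tau_{i-1}/\tau_i,\tau')=0$.

For $i=s'+1=s+j$, the Leibniz rule and separation of cuspidal supports show that $L(\m)^{(j)}$ is a direct summand of $\tau^{(i)}$, and that $L(\n)$ is a direct summand of ${}^{(i-1)}\tau'$. Therefore
\[
\Hom_{G_N}(\tau/\tau_i,\tau')\cong\Hom_{G_N}(\tau_{i-1}/\tau_i,\tau')\ne0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:equiv}}
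Theorem \ref{thm:main} is the equivalence of (a) and (b). We prove Theorem \ref{thm:equiv} for arbitrary $\m$ and $\n$, with (a) replaced by $h_N(\m,\n)\ne0$ for any one $N$ for which this number is defined.

Theorem \ref{thm:necessary} gives (a)$\Rightarrow$(b). Lemma \ref{lem:menger} and Proposition \ref{prop:dominate} give (b)$\Rightarrow$(c)$\Rightarrow$(d). The implication (d)$\Rightarrow$(e) follows from (C1), and (e)$\Rightarrow$(d) follows from Lemma \ref{lem:regular}(3) and Proposition \ref{prop:dominate}.

Assume (d). Apply Lemma \ref{lem:enlarge} to each pair of lines in turn. Take the ends so large that each new segment is $\ll$-maximal among all the segments present when it is adjoined. The resulting pair $(\widetilde\m,\widetilde\n)$ satisfies the hypotheses of Corollary \ref{cor:derivative}. By Lemmas \ref{lem:swap} and \ref{lem:layer},
\[
h_M(\widetilde\m,\widetilde\n)=h_M(\widetilde\m^\vee,\widetilde\n^\vee)\ne0
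\]
for all large $M$. Delete the new segments in the reverse order. Proposition \ref{prop:delete} gives $h_M(\m,\n)\ne0$. Taking $M\equiv N\pmod 2$ and using Lemma \ref{lem:swap}, we obtain $h_N(\m,\n)\ne0$. \qed

\section{Unitary relevance and other special cases}\label{sec:special}

\subsection{Proof of Corollary \ref{cor:unitary}}
For $\rho\in\Delta$, any $k$ copies of the pair $(\nu^{-1/2}\Delta,\nu^{1/2}\Delta)$ form a $\rho$-matching. The only segment inside it is $\Delta$. So \eqref{eq:star} is necessary.

Conversely, assume \eqref{eq:star}. Call $y\in\Hom_1(V,V)$ \emph{level} if it maps each summand $V(\Delta)$ into the sum of the summands $V(\nu^{-1}\Delta)$. Such a $y$ is a collection of linear maps
\[
\C^{d_\m(\nu^{1/2}\Delta)}\to\C^{d_\m(\nu^{-1/2}\Delta)}.
\]
By \eqref{eq:star}, each of these factors through $\C^{d_\n(\Delta)}$. Hence every level $y$ lies in $\Omega(V,W)$, and symmetrically for $W$. By Lemma \ref{lem:regular}(3), Proposition \ref{prop:dominate} and Theorem \ref{thm:equiv}, it suffices to find a regular level element on each of $V$ and $W$. We treat $V$.

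If $L(\m)$ is unramified, all members of $\m$ are single points, and every $y$ is level.

If $L(\m)$ is almost unitary, we use the $\mathfrak{sl}_2$ argument that is familiar for Arthur parameters (compare \cite[\S6]{CFMMX}). Identify the summand $V_i=V(\nu^{\alpha_i}\m_{\rho_i}(u_i,v_i))$ with the irreducible $\mathfrak{sl}_2\times\mathfrak{sl}_2$-module $\C^{u_i}\otimes\C^{v_i}$. Here $x$ is the first raising operator, and the weight $(p,q)$ has degree $\nu^{\alpha_i+(p+q)/2}\rho_i$. Let $y$ be the second lowering operator. It is level.

The space $\Hom_1(V_i,V_j)$ vanishes unless $\rho_i\cong\rho_j$. In that case it is spanned by the vectors of $\Hom_\C(V_i,V_j)$ that are killed by $\mathrm{ad}\,x$ and have a weight $(p,q)$ with
\[
\alpha_j-\alpha_i+\tfrac12(p+q)=-1 .
\]
For such a vector $p\ge0$, and so $q\le-2+2(\alpha_i-\alpha_j)<0$. In a finite-dimensional $\mathfrak{sl}_2$-module, every vector of negative weight lies in the image of the lowering operator. Hence $\mathrm{ad}\,y:\Hom_0(V,V)\to\Hom_1(V,V)$ is surjective. The orbit of $y$ under the graded automorphisms of $(V,x)$ is therefore open. It meets the regular set, so $y$ is regular. \qed

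\subsection{Comparison with Gan--Gross--Prasad relevance}
Suppose that $\pi$ and $\pi'$ are both almost unitary. Fix $\rho$, $u$ and a coset $A\in\R/\Z$. Record a summand $\nu^\alpha\m_\rho(u,v)$ by the set $\{\alpha-\frac{v-1}2,\dots,\alpha+\frac{v-1}2\}$ of centres of its segments. Since $|\alpha|<\frac12$, the sets coming from $\m$ and lying in $A$ are nested, say $I_1\supset I_2\supset\cdots$. So are those coming from $\n$ and lying in $A+\frac12$, say $J_1\supset J_2\supset\cdots$. Complete both lists by empty sets.

Condition \eqref{eq:star} says that, for every $k$, the set $J_k$ contains the midpoints of consecutive elements of $I_k$, and vice versa. Equivalently, either both sets have at most one element, or their minima differ by $\frac12$ and their maxima differ by $\frac12$. In the second case, their parameters $(v,\alpha)$ and $(v',\beta)$ satisfy
\[
(v',\beta)=(v\pm1,\alpha)\qquad\text{or}\qquad(v',\beta)=(v,\alpha\pm\tfrac12).
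\]
Thus \eqref{eq:star} gives a pairing of Speh summands obeying these relations, in which every unpaired summand has $v=1$. Conversely, any such pairing implies \eqref{eq:star}, because the sets are nested.

When $\pi$ and $\pi'$ are unitary, the pairing $I_k\leftrightarrow J_k$ is compatible with $\alpha\mapsto-\alpha$. It therefore pairs whole complementary series factors. The relations above become conditions (R1)--(R4) of \cite[Definition 1]{Pat}, and we recover \cite[Theorem 1.1]{Pat}.

\subsection{Ladder representations}
The multisegment of a generic representation has no non-empty matching, so it imposes no inequality. For a ladder, only matchings of size one matter.

\begin{corollary}
Let $\m$ be a ladder $\Delta_1\ll\dots\ll\Delta_r$ on one line, and let $\n$ be arbitrary. The inequalities of Definition \ref{def:interlace} for matchings in $\m$ hold if and only if, whenever $\Delta_i$ precedes $\Delta_{i+1}$, some member $\Gamma_i$ of $\n$ on the line of $\nu^{1/2}\Delta_i$ satisfies $\Delta_i\ll\Gamma_i\ll\Delta_{i+1}$.
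\end{corollary}

\begin{proof}
Such a pair $(\Delta_i,\Delta_{i+1})$ is a matching of size one, which proves necessity. Conversely, suppose that $(\Delta_i,\Delta_j)$ is a pair of a $\rho$-matching. Then $\Delta_i$ precedes $\Delta_{i+1}$, and $\Delta_i\ll\Gamma_i\ll\Delta_j$. These inequalities force $\rho\in\Gamma_i$. The $\Gamma_i$ are distinct for distinct $i$, so the required inequality holds.
\end{proof}

\subsection{Irreducible quotients of derivatives}
Chan \cite{Ch2} showed that the irreducible quotients of $\pi^{(j)}$ are obtained by iterating derivatives along essentially square-integrable representations. Our results describe their parameters directly.

\begin{corollary}
The representation $L(\ttt)$ is a quotient of a Bernstein--Zelevinsky derivative of $L(\m)$ if and only if both of the following hold:
\begin{enumerate}
\item $\ttt$ is obtained from $\m$ by removing an initial part, possibly empty or whole, from each member;
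\item $\m$ and $\nu^{1/2}\ttt$ interlace.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $L(\ttt)$ be a quotient of $L(\m)^{(j)}$. Then (2) follows from Lemma \ref{lem:layer} and Theorem \ref{thm:necessary}. Order the factors of $\lambda(\m)$ by decreasing ends on each line. Every piece of the Leibniz filtration of $\lambda(\m)^{(j)}$ is then some $\lambda(\ttt')$ with $\ttt'$ as in (1). Since $L(\ttt)$ is a quotient of one of these pieces, (1) holds.

Conversely, put $\n=\nu^{1/2}\ttt$. By (1), the space $\Hom_{1/2}(V(\m^\vee),V(\n^\vee))$ contains a surjection. Interlacing is preserved by taking contragredients. So $V(\m^\vee)$ and $V(\n^\vee)$ dominate each other, by (2), Lemma \ref{lem:menger} and Proposition \ref{prop:dominate}. Now apply Corollary \ref{cor:derivative} to $(\m^\vee,\n^\vee)$.
\end{proof}

\subsection{Two examples}
These show that two natural simplifications of the criterion fail.

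\begin{example}[Matchings of all sizes are needed]
Let $\m=k[-\frac12]+k[\frac12]$, and let $\n$ be $(k-1)[0]$ together with an auxiliary cuspidal representation of $G_k$. All the inequalities for matchings of size less than $k$ hold. The one of size $k$ fails, so $\Hom_{G_{2k-1}}(L(\m),L(\n))=0$.
\end{example}

\begin{example}[Jordan types do not suffice]
In Theorem \ref{thm:equiv}(e), it is not enough to ask that $ST$ and $TS$ have Jordan types $\m^\#$ and $\n^\#$. Consider the second pair of Example \ref{ex:one}, for which the Hom space vanishes. Let $T$ and $S$ be given by the basic maps along
\[
[2,5]\to[\tfrac12,\tfrac92]\to[0,3],\qquad[3,4]\to[\tfrac52]\to[1,2].
\]
Here $\Hom_1(W,W)=0$, so $TS$ has Jordan type $\n^\#$. Every element of $\Hom_1(V,V)$ has square zero, so its Jordan type is determined by its ranks. The map $ST$ has ranks $1,2,1$ in degrees $2,3,4$. By Lemma \ref{lem:rank}, its rank is the largest possible in every degree. Hence it has Jordan type $\m^\#$.
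\end{example}

\end{document}
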